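\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\ap}{\mathbf{a}}
\newcommand{\betti}{\beta^{(2)}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Symp}{\operatorname{Sp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
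\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[$L^2$-Betti numbers of universal lattices]{Non-vanishing at the rank and the $L^2$-Betti numbers of universal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all $L^2$-Betti numbers of the commutative and noncommutative universal lattices. Let $n\ge 3$ and $d\ge 2$. The $L^2$-Betti numbers of $\SL_n(\bbZ[x_1,\dots,x_d])$ vanish except in degree $n-1$, where the value is infinite. Those of $\SL_n(\bbZ[x])$ and $\EL_n(\bbZ\langle x_1,\dots,x_d\rangle)$ vanish in every degree. The non-vanishing is a case of a general theorem, which shows in particular that a Chevalley group of rank~$r$ over $A[x,y]$ has infinite $r$-th $L^2$-Betti number for every countable integral domain~$A$.
\end{abstract}

\maketitle

\section{Introduction}

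The theories of Cheeger--Gromov~\cite{CG} and L\"uck~\cite{Lueck} assign $L^2$-Betti numbers $\betti_i(\Gamma)\in[0,\infty]$ to every countable group~$\Gamma$. For arithmetic groups such as $\SL_n(\bbZ)$ they were determined by A.~Borel~\cite{Borel} through analysis on symmetric spaces. That method does not apply over larger rings, where the basic examples are the \emph{universal lattices} $\SL_n(\bbZ[x_1,\dots,x_d])$. U.~Bader, A.~Furman and R.~Sauer~\cite{BFS} proved that $\betti_i(\SL_n(R))=0$ for $i<n-1$ and every infinite integral domain~$R$. They also obtained vanishing in degree $n-1$ for infinite fields and for some rings of algebraic numbers or rational functions with many units.

In this article we study what happens from degree $n-1$ on, and we give the complete answer for the universal lattices. We begin with the general results on which the answer rests.

Rings are countable and unital. Throughout, $G$ is a simply connected Chevalley group scheme over $\bbZ$ with an irreducible root system of rank $r\ge 1$, for example $\SL_{r+1}$ or $\Symp_{2r}$.

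\begin{definition}\label{def:degree}
Let $R$ be an integral domain with field of fractions~$K$.
\begin{enumerate}
\item A \emph{degree function} on $R$ is a map $\deg\colon R\setminus\{0\}\to\{0,1,2,\dots\}$, not identically zero and extended by $\deg 0=-\infty$, such that
\[
\deg(ab)=\deg a+\deg b,\qquad \deg(a+b)\le\max(\deg a,\deg b).
\]
We extend it to $K$ by $\deg(a/b)=\deg a-\deg b$. Then $\calO=\{a\in K\mid \deg a\le 0\}$ is a discrete valuation ring. We write $\kappa$ for its residue field and $R_0=R\cap\calO$. The field of fractions $k$ of $R_0$ lies in $\calO$, so it embeds in~$\kappa$.
\item The degree function is \emph{transcendental} if $\kappa$ is not algebraic over~$k$.
\item It is \emph{of finite type} if the additive group $\{a\in R\mid\deg a\le j\}$ is finitely generated for every~$j$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:graded}
On a graded domain $R=\bigoplus_{j\ge 0}R_j\ne R_0$, the degree of the highest homogeneous component is a degree function. It is transcendental if $K$ has transcendence degree at least~$2$ over~$k$. Indeed, choose homogeneous $x,y\in R$ that are algebraically independent over~$k$, and put $t=x^{\deg y}/y^{\deg x}$. Every non-zero polynomial in $t$ over $k$ is a quotient of non-zero homogeneous elements of equal degree, so it is a unit of~$\calO$. Hence the residue of $t$ is transcendental over~$k$. This applies to $A[x_1,\dots,x_d]$ for every integral domain $A$ and $d\ge 2$. For $d=1$ one has $\kappa=k$.
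\end{example}

Our main general result shows that the vanishing range of~\cite{BFS} is sharp for all these rings.

\begin{theorem}\label{thm:main}
Let $R$ be an integral domain with a transcendental degree function. Then $\betti_i(G(R))=0$ for $i<r$, and
\[
\betti_r(G(R))=\infty.
\]
\end{theorem}

It is complemented by a vanishing theorem above the rank (proved in Subsection~\ref{subsec:above}).

\begin{theorem}\label{thm:above}
Let $R$ be an integral domain with a degree function of finite type. Assume that either
\begin{enumerate}
\item $R_0$ is finite, or
\item $R_0=\bbZ$ and $G=\SL_{r+1}$.
\end{enumerate}
Then $\betti_i(G(R))=0$ for every $i>r$.
\end{theorem}

The two theorems and Example~\ref{ex:graded} give the following.

\begin{corollary}\label{cor:graded}
Let $R=\bigoplus_{j\ge0}R_j$ be a finitely generated graded domain. Assume that $R_0$ is finite and $R$ has Krull dimension at least~$2$, or that $R_0=\bbZ$, $R$ has Krull dimension at least~$3$ and $G=\SL_{r+1}$. Then $\betti_r(G(R))=\infty$, and all other $L^2$-Betti numbers of $G(R)$ vanish.
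\end{corollary}

For the universal lattices we obtain the following answer (see Subsection~\ref{subsec:universal}).

\begin{theorem}\label{thm:universal}
Let $n\ge 2$ and $d\ge 1$. Then
\[
\betti_i\bigl(\SL_n(\bbZ[x_1,\dots,x_d])\bigr)=
\begin{cases}
\infty&\text{if $i=n-1$ and $d\ge 2$,}\\
\infty&\text{if $i=1$, $n=2$ and $d=1$,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{theorem}

Let $\EL_n(R)$ be the group generated by the elementary matrices $e_{ij}(a)$, $a\in R$. The \emph{noncommutative universal lattices} $\EL_n(\bbZ\langle x_1,\dots,x_d\rangle)$ behave differently, as we show in Section~\ref{sec:free}.

\begin{theorem}\label{thm:free}
Let $n\ge 3$, $d\ge 1$, and let $R=\bbZ\langle x_1,\dots,x_d\rangle$ be the free associative ring. If $\EL_n(R)\le\Gamma\le\GL_n(R)$, then $\betti_i(\Gamma)=0$ for every $i\ge 0$.
\end{theorem}

For $n\ge 3$ both families have property~(T), by work of Y.~Shalom and L.~Vaserstein~\cite{Shalom} and of M.~Ershov and A.~Jaikin-Zapirain~\cite{EJ}. This accounts for degree~$1$. F.~Ji and S.~Ye~\cite{JY} extended the vanishing below degree $n-1$ to all infinite commutative rings and to a class of noncommutative ones. We know of no earlier computation of an $L^2$-Betti number of a universal lattice with $n\ge3$, $d\ge1$ in a degree $\ge n-1$. That this degree is special was indicated by the theorem of K.-U.~Bux, A.~Mohammadi and K.~Wortman~\cite{BMW} that $\SL_n(\bbZ[x])$ is not of type $FP_{n-1}$. By Theorem~\ref{thm:universal}, however, the $L^2$-Betti numbers for $n\ge3$ detect this failure of finiteness only from two variables on.

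By D.~Gaboriau's theorem~\cite{Gaboriau}, measure equivalent groups have proportional $L^2$-Betti numbers. Since $\betti_i$ is finite for groups of type $FP_i(\bbQ)$, we get:

\begin{corollary}
Let $n,d\ge 2$. No group of type $FP_{n-1}(\bbQ)$ is measure equivalent to $\SL_n(\bbZ[x_1,\dots,x_d])$. In particular, the linear Kazhdan group $\SL_3(\bbZ[x,y])$ is not measure equivalent to any finitely presented group.
\end{corollary}

Some restriction on $G$ is necessary in part~(2) of Theorem~\ref{thm:above}, by the next result (proved in Subsection~\ref{subsec:constants}).

\begin{theorem}\label{thm:constants}
If $\betti_i(G(\bbZ))\ne 0$, then $\betti_i(G(\bbZ[x_1,\dots,x_d]))=\infty$ for every $d\ge 1$.
\end{theorem}

\begin{example}
For $n,d\ge2$ the group $\Symp_{2n}(\bbZ[x_1,\dots,x_d])$ has infinite $L^2$-Betti numbers in the two distinct degrees $n$ and $n(n+1)/2$.
\end{example}

\begin{remark}
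To prove Theorem~\ref{thm:main} we reduce apartments of the Tits building of $G(K)$ modulo the maximal ideal of $\calO$ and sum over $G(R)$. This gives homomorphisms from the Steinberg module to the group ring. There are exponentially many suitable apartments of bounded degree, while each of them contributes only polynomially many terms to the sums. A trace inequality turns this discrepancy into infinite dimension.

Several ingredients have precedents. The vanishing below the rank is a variant of the argument of~\cite{BFS}, and the Tits building is used in the same way for arithmetic groups in~\cite{ABFG}. Reduction maps between Steinberg modules appear in~\cite{LS}. Local cocycles on a Euclidean building are summed over an orbit in~\cite{CK}, following Wortman, to produce cohomology with trivial coefficients. The action behind Theorem~\ref{thm:above} is the one used for $\bbZ[x]$ in~\cite{BMW}. The proof of Theorem~\ref{thm:free} rests on P.~M.~Cohn's weak algorithm~\cite{CohnBook} and is modelled on C.~Soul\'e's description~\cite{Soule} of the action of $G(\bbQ[x])$ on its building.
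\end{remark}

\begin{remark}
Units have degree zero. Thus a ring generated by its units, such as $\bbZ[x^{\pm1},y^{\pm1}]$, has no degree function, and our results do not decide whether $\betti_r(G(R))$ vanishes for such rings.
\end{remark}

\section{$L^2$-cohomology}\label{sec:review}

We work with L\"uck's dimension function for modules over the group von Neumann algebra $L(\Gamma)$; see~\cite[Chapter~6]{Lueck}. For a left $\bbC\Gamma$-module $V$ we put
\[
\betti_i(\Gamma;V)=\dim_{L(\Gamma)}\Tor_i^{\bbC\Gamma}(L(\Gamma),V),
\]
which is zero for $i<0$. Then $\betti_i(\Gamma)=\betti_i(\Gamma;\bbC)$. A group or a module is \emph{$L^2$-acyclic} if all its $L^2$-Betti numbers vanish.

The dimension is additive for short exact sequences and arbitrary direct sums. Hence $\betti_i(\Gamma;-)$ is additive for direct sums, and an exact sequence $0\to V'\to V\to V''\to 0$ gives
\begin{equation}\label{eq:shift}
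\betti_i(\Gamma;V'')\le\betti_i(\Gamma;V)+\betti_{i-1}(\Gamma;V'),
\end{equation}
with equality if $V$ is $L^2$-acyclic. For $\Lambda\le\Gamma$ the functor $L(\Gamma)\otimes_{L(\Lambda)}-$ is exact and preserves dimension~\cite[Theorem~6.29]{Lueck}. Therefore
\begin{equation}\label{eq:induction}
\betti_i(\Gamma;\bbC\Gamma\otimes_{\bbC\Lambda}V)=\betti_i(\Lambda;V)
\end{equation}
for every $\bbC\Lambda$-module~$V$.

We use the K\"unneth formula and the equality $\betti_i(\Lambda)=[\Gamma:\Lambda]\,\betti_i(\Gamma)$ for subgroups of finite index~\cite[Theorem~6.54]{Lueck}, as well as the following two theorems.
\begin{itemize}
\item (Cheeger--Gromov~\cite{CG}) A group with an infinite amenable normal subgroup is $L^2$-acyclic.
\item (Borel~\cite{Borel}, see also~\cite{Olbrich}) Let $\Lambda$ be a lattice in a connected linear semisimple Lie group~$H$. Then $\betti_i(\Lambda)\ne0$ if and only if $H$ has a compact Cartan subgroup and the symmetric space of $H$ has dimension~$2i$. The non-uniform case follows from the uniform one by~\cite{Gaboriau}.
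\end{itemize}
In particular, $\SL_n(\bbZ)$ is $L^2$-acyclic for $n\ge3$. The next two lemmas provide our upper and lower bounds.

\begin{lemma}\label{lem:upper}
Let $\Gamma$ act on a contractible simplicial complex $X$ in such a way that the stabilizer $\Gamma_\sigma$ of each simplex $\sigma$ fixes $\sigma$ pointwise. If $\betti_{i-\dim\sigma}(\Gamma_\sigma)=0$ for every~$\sigma$, then $\betti_i(\Gamma)=0$.
\end{lemma}

\begin{proof}
Split the augmented chain complex of $X$ into short exact sequences. By~\eqref{eq:shift} we get $\betti_i(\Gamma)\le\sum_{p}\betti_{i-p}(\Gamma;C_p(X))$. The module $C_p(X)$ is a direct sum of modules $\bbC[\Gamma/\Gamma_\sigma]$ with $\dim\sigma=p$, so every term vanishes by~\eqref{eq:induction}.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $V$ be a $\bbC\Gamma$-module, let $z_1,\dots,z_M\in V$, and let $\varphi_1,\dots,\varphi_M\colon V\to\bbC\Gamma$ be homomorphisms. Suppose that, for every $j$, the coefficient of the identity in $\varphi_j(z_j)$ is~$1$ and $\sum_l\|\varphi_l(z_j)\|_2^2\le N$. Then $\betti_0(\Gamma;V)\ge M/N$.
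\end{lemma}

\begin{proof}
Consider the matrix $A=(\varphi_l(z_j))_{j,l}$ in the von Neumann algebra $\Mat_M(L(\Gamma))$, with the standard trace satisfying $\tr 1=M$. Let $P$ be the range projection of~$A$. The endomorphism $\xi\mapsto\xi A$ of $L(\Gamma)^M$ factors through $L(\Gamma)\otimes_{\bbC\Gamma}V$, and its kernel is $L(\Gamma)^M(1-P)$. Hence $\betti_0(\Gamma;V)\ge\tr P$. By the Cauchy--Schwarz inequality,
\[
M^2=|\tr A|^2=|\tr(PA)|^2\le\tr(P)\tr(A^*A)\le\tr(P)\,MN.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix a split maximal torus $T$ of $G$ and a Borel subgroup $B=TU$. Let $U^-$ be the opposite unipotent subgroup, and let $x_\alpha$ denote the parametrization of the root subgroup of a root~$\alpha$. Let $W$ be the Weyl group, with length function $\ell$ and longest element~$w_0$. We represent the elements of $W$ in $G(\bbZ)$. We also fix a closed embedding $G\subset\SL_m$ over $\bbZ$ in which $T$ is diagonal. Thus $G(R)=G(K)\cap\Mat_m(R)$ whenever $R$ is a subring of a field~$K$.

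\subsection{The Steinberg module and dimension-shifting}

Let $K$ be a field. The Tits building $\Delta(K)$ is the $(r-1)$-dimensional complex whose simplices are the cosets $gP(K)$, where $g\in G(K)$ and $P\supset B$ is a proper parabolic subgroup. We write $gB$ for the chamber $gB(K)$ and orient simplices by an ordering of the types. The \emph{Steinberg module} $\St(K)$ is the space of reduced $(r-1)$-cycles of $\Delta(K)$ with complex coefficients. We write $\langle z,c\rangle$ for the coefficient of a chamber $c$ in $z\in\St(K)$. The standard apartment $\Sigma$ has the fundamental cycle
\[
\ap_K=\sum_{w\in W}(-1)^{\ell(w)}\,wB\in\St(K),
\]
which is fixed by $T(K)$. By the Solomon--Tits theorem (see~\cite[Chapter~4]{AB}), the reduced homology of $\Delta(K)$ is concentrated in degree $r-1$, and the cycles $u\ap_K$, $u\in U(K)$, form a basis of $\St(K)$.

\begin{prop}\label{prop:shift}
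Let $R$ be an infinite integral domain with field of fractions $K$, and let $\Gamma\le G(R)$ have finite index. Then
\[
\betti_i(\Gamma)=\betti_{i-r}(\Gamma;\St(K))\quad\text{for every $i$.}
\]
In particular, $\betti_i(\Gamma)=0$ for $i<r$.
\end{prop}

\begin{proof}
The stabilizer in $G(K)$ of a simplex of $\Delta(K)$ is a proper parabolic subgroup. Its unipotent radical contains $gx_\alpha(K)g^{-1}$ for some $g\in G(K)$ and some root~$\alpha$. The entries of $gx_\alpha(s)g^{-1}-1$ are polynomials in $s$ over $K$ without constant term. So there is a non-zero $f\in R$ with $gx_\alpha(fR)g^{-1}\subset G(R)$. It follows that the stabilizer in $\Gamma$ has an infinite nilpotent normal subgroup. By~\eqref{eq:induction} the chain modules in the exact sequence
\[
0\to\St(K)\to C_{r-1}(\Delta(K))\to\dots\to C_0(\Delta(K))\to\bbC\to0
\]
are $L^2$-acyclic. Now apply the equality case of~\eqref{eq:shift} $r$ times.
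\end{proof}

\subsection{Reduction of apartments}

Let $\calO$ be a discrete valuation ring with field of fractions $K$ and residue field~$\kappa$. We denote reduction by a bar. The Iwasawa decomposition $G(K)=G(\calO)B(K)$ gives maps
\[
G(K)/P(K)=G(\calO)/P(\calO)\to G(\kappa)/P(\kappa).
\]
They form a type-preserving simplicial map $\Delta(K)\to\Delta(\kappa)$, which induces a $G(\calO)$-equivariant \emph{reduction map}
\[
\rho\colon\St(K)\to\St(\kappa),\qquad\rho(\ap_K)=\ap_\kappa.
\]

\begin{lemma}\label{lem:reduction}
If $g\in G(K)$ and $\rho(g\ap_K)\ne0$, then $g\in G(\calO)T(K)$. In particular, $\rho(g\ap_K)$ is then a translate of~$\ap_\kappa$.
\end{lemma}

\begin{proof}
For $u\in U(\kappa)$ the only chamber of $u\ap_\kappa$ opposite to $B$ is $uw_0B$, and this chamber determines~$u$. Hence the support of every non-zero element of $\St(\kappa)$ contains a chamber opposite to~$B$. Since $G(\kappa)$ is transitive on chambers, the same holds with any chamber in place of~$B$. Thus the support contains a pair of opposite chambers.

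It follows that the apartment $g\Sigma$ has chambers $c,c'$ whose reductions are opposite. We are free to multiply $g$ on the left by elements of $G(\calO)$, so we may assume $c=B$. Write $c'=hB$ with $h\in G(\calO)$. Then $\bar h$ lies in the big cell $Uw_0B\cong U\times B$, which is an open subscheme of~$G$. As $\calO$ is local, $h\in U(\calO)w_0B(\calO)$. After multiplying $g$ by an element of $U(\calO)$ we have $c=B$ and $c'=w_0B$. Opposite chambers lie in a unique apartment, so $g\Sigma=\Sigma$. After a further multiplication by an element of $W$, the element $g$ fixes $B$, and hence also its opposite $w_0B$ in~$\Sigma$. Thus $g\in T(K)$.
\end{proof}

From now on $R$ has a degree function, and we use the notation of Definition~\ref{def:degree}. Note that $R$ is infinite and that $G(R)\cap G(\calO)=G(R_0)$. The next lemma is where we use that degrees are non-negative.

\begin{lemma}\label{lem:finite}
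Let $g\in G(K)$, and let $f\in R\setminus\{0\}$ satisfy $fg\in\Mat_m(R)$. Then there are at most $(m\deg f+1)^m$ cosets $\gamma G(R_0)$ in $G(R)$ with $\rho(\gamma^{-1}g\ap_K)\ne0$.
\end{lemma}

\begin{proof}
For each such coset choose a representative $\gamma$ and, by Lemma~\ref{lem:reduction}, a decomposition $\gamma^{-1}g=h\tau$ with $h\in G(\calO)$ and $\tau=\operatorname{diag}(\tau_1,\dots,\tau_m)\in T(K)$. Every column of $h$ contains a unit of~$\calO$. So the largest degree of an entry in the $j$-th column of $f\gamma^{-1}g$ is
\[
d_j=\deg f+\deg\tau_j.
\]
This matrix has entries in $R$, so $d_j\ge0$. Since $\det\tau=1$, we have $\sum_jd_j=m\deg f$. There are at most $(m\deg f+1)^m$ such tuples $(d_1,\dots,d_m)$. If $\gamma'^{-1}g=h'\tau'$ gives the same tuple, then $\tau\tau'^{-1}\in G(\calO)$, and
\[
\gamma^{-1}\gamma'=h\tau\tau'^{-1}h'^{-1}\in G(R)\cap G(\calO)=G(R_0).\qedhere
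\]
\end{proof}

\subsection{Exponentially many rigid chambers}

Let $\bar k$ be an algebraic closure of $k$, and let $Z$ be the center of $G(\bar k)$, a finite group.

\begin{lemma}\label{lem:chambers}
Assume that the degree function is transcendental. Then there is a constant $C$ such that for every integer $e\ge1$ there are $g_1,\dots,g_{2^e}\in G(\calO)$ and $f\in R\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item $\deg f\le Ce$, and $fg_j\in\Mat_m(R)$ for every~$j$.
\item Let $c_j$ be the chamber $\bar g_jB$ of $\Delta(\kappa)$. If $h\in G(k)$ and $hc_j=c_l$, then $h\in Z$ and $j=l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_0$ be the prime field of $k$ and $\bar k_0\subset\bar k$ its algebraic closure. The points $yB$ with $y\in U^-(\bar k_0)$ are Zariski dense in the flag variety $G/B$ over~$\bar k$. So the intersection of their stabilizers in $G(\bar k)$ is the intersection of all Borel subgroups, which is~$Z$. By the descending chain condition for closed subgroups, finitely many of these points, say $y_1B,\dots,y_sB$, already have common stabilizer~$Z$.

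Choose $\xi_1,\dots,\xi_s\in\bar k_0$ of pairwise distinct degrees over $k_0$ such that $y_i\in U^-(k_0(\xi_i))$. Let $F\in k_0[X]$ be the product of their minimal polynomials. As a scheme, $U^-$ is an affine space. Hence the Chinese remainder theorem yields $u\in U^-(k_0[X])$ with $u(\xi_i)=y_i$ for all~$i$. Fix a negative root $\alpha$. Let $p_1,\dots,p_{2^e}$ be the polynomials of degree less than $e$ with coefficients in $\{0,1\}$, and put
\[
u_j=u\cdot x_\alpha(Fp_j)\in U^-(k_0[X]).
\]
These elements are pairwise distinct, and $u_j(\xi_i)=y_i$ for all $i,j$. Their matrix entries have degree at most $De$ in $X$, for an integer $D$ independent of~$e$.

Choose $t=a/b\in\calO$, with $a,b\in R$, whose residue $\bar t$ is transcendental over~$k$. Set $g_j=u_j(t)\in G(\calO)$. Property~(1) holds with $C=D\deg b$ and $f=f_0b^{De}$, where $f_0\in R_0\setminus\{0\}$ is a common denominator of the coefficients of the entries of all~$u_j$.

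Suppose that $h\in G(k)$ and $hc_j=c_l$. Then $u_l(\bar t)^{-1}hu_j(\bar t)\in B(\kappa)$. As $\bar t$ is transcendental over $k$, this means that $u_l^{-1}hu_j\in B(k[X])$. Evaluation at $X=\xi_i$ shows that $h$ fixes each $y_iB$, so $h\in Z$. Thus $h$ is central and lies in $B(k)$. We conclude that $u_l^{-1}u_j\in B(k[X])\cap U^-(k[X])=\{1\}$, and $j=l$.
\end{proof}

\subsection{Conclusion of proof of Theorem~\ref{thm:main}}

Let $\Gamma=G(R)$ and $\Gamma_0=G(R_0)$. By Proposition~\ref{prop:shift} it remains to show that $\betti_0(\Gamma;\St(K))=\infty$. Fix $e\ge1$, put $M=2^e$, and take $g_j$ and $c_j$ from Lemma~\ref{lem:chambers}. For $z\in\St(K)$ and $1\le l\le M$ consider the formal sum
\[
\varphi_l(z)=\sum_{\gamma\in\Gamma}\bigl\langle\rho(\gamma^{-1}z),c_l\bigr\rangle\,\gamma.
\]
It is linear in $z$, and $\varphi_l(\gamma z)=\gamma\varphi_l(z)$ for $\gamma\in\Gamma$.

Let $z=g\ap_K$ with $g\in G(K)$, and let $f\in R\setminus\{0\}$ satisfy $fg\in\Mat_m(R)$. We count the pairs $(\gamma,l)$ for which the coefficient of $\gamma$ in $\varphi_l(z)$ is non-zero. By Lemma~\ref{lem:finite}, $\gamma$ lies in one of at most $(m\deg f+1)^m$ cosets $\delta\Gamma_0$. For $\gamma=\delta h$ with $h\in\Gamma_0$, the coefficient is $\langle\rho(\delta^{-1}z),hc_l\rangle$. By Lemma~\ref{lem:reduction}, the cycle $\rho(\delta^{-1}z)$ has $|W|$ non-zero coefficients, all equal to~$\pm1$. By Lemma~\ref{lem:chambers}(2), the fibres of the map $(h,l)\mapsto hc_l$ have at most $|Z|$ elements. Hence the sums $\varphi_l(z)$ are finite, and
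\begin{equation}\label{eq:count}
\sum_{l=1}^M\|\varphi_l(g\ap_K)\|_2^2\le|Z|\,|W|\,(m\deg f+1)^m.
\end{equation}
Since the cycles $g\ap_K$ span $\St(K)$, each $\varphi_l$ is a homomorphism $\St(K)\to\bbC\Gamma$.

Now let $z_j=g_j\ap_K$. The coefficient of the identity in $\varphi_j(z_j)$ is $\langle\bar g_j\ap_\kappa,\bar g_jB\rangle=1$. Lemma~\ref{lem:lower}, together with~\eqref{eq:count} and Lemma~\ref{lem:chambers}(1), gives
\[
\betti_0(\Gamma;\St(K))\ge\frac{2^e}{|Z|\,|W|\,(mCe+1)^m}.
\]
The right-hand side tends to infinity with~$e$.\qed

\section{Applications}

\subsection{Vanishing above the rank}\label{subsec:above}

In case~(2) of Theorem~\ref{thm:above} the stabilizers in the Bruhat--Tits building are arithmetic groups, and they may have $L^2$-cohomology in positive degrees. We show that this happens only for simplices of correspondingly small dimension.

\begin{lemma}\label{lem:orders}
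Let $A$ be an order in a finite-dimensional $\bbQ$-algebra~$E$. If $E$ is not semisimple, then $A^\times$ is $L^2$-acyclic. If $E$ is semisimple and has $q$ noncommutative simple factors, then $\betti_j(A^\times)=0$ for $j>q$.
\end{lemma}

\begin{proof}
If the radical $J$ of $E$ is non-zero, then $1+(J\cap A)$ is an infinite nilpotent normal subgroup of~$A^\times$.

Let $E$ be semisimple. The unit groups of any two orders in $E$ are commensurable, so the K\"unneth formula reduces us to the case that $E$ is simple. If $E$ is commutative, then $A^\times$ is abelian and $\betti_j(A^\times)=0$ for $j>0$. Otherwise we must show vanishing for $j>1$. This is clear if $A^\times$ has infinite center. By Dirichlet's unit theorem we may thus assume that the center of $E$ is $\bbQ$ or an imaginary quadratic field. Then the elements of reduced norm~$1$ have finite index in~$A^\times$. By the theorem of Borel and Harish-Chandra they form a lattice in $\SL_s(\bbR)$, $\SL_s(\bbC)$ or $\SL_s(\bbH)$ for some $s\ge1$. The only non-compact group in this list with a compact Cartan subgroup is $\SL_2(\bbR)$, whose symmetric space has dimension~$2$. Borel's theorem gives the claim.
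\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:above}]
The group $\Gamma=G(R)$ acts on the Bruhat--Tits building $X$ of $G$ for the discrete valuation $-\deg$ of~$K$. This is a contractible simplicial complex of dimension~$r$. The action preserves types, and the matrix entries of the stabilizer of a simplex have bounded degree; see~\cite{BT}, and~\cite[Section~6.9]{AB} for $\SL_n$.

In case~(1) the ring $R$ has positive characteristic, so it has only finitely many elements of degree at most any given bound. All stabilizers $\Gamma_\sigma$ are therefore finite, and Lemma~\ref{lem:upper} applies for $i>r$.

Consider case~(2), and put $n=r+1$. Let $\pi$ be a uniformizer of~$\calO$. A $p$-simplex $\sigma$ of $X$ is given by a chain of $\calO$-lattices in $K^n$,
\[
L_0\supsetneq L_1\supsetneq\dots\supsetneq L_p\supsetneq L_{p+1}=\pi L_0.
\]
The ring $A=\{a\in\Mat_n(R)\mid aL_s\subset L_s\text{ for all }s\}$ consists of matrices with entries of bounded degree. Its additive group is thus finitely generated, and $A$ is an order in the algebra $E=\bbQ A\subset\Mat_n(K)$. We have $\Gamma_\sigma=A^\times\cap\SL_n(R)$. This group has index at most $2$ in $A^\times$, because $R^\times=R_0^\times=\{\pm1\}$. By Lemmas~\ref{lem:upper} and~\ref{lem:orders} it suffices to prove the following: if $E$ is semisimple with $q$ noncommutative simple factors, then
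\begin{equation}\label{eq:pq}
p+q\le n-1.
\end{equation}

Since $\bbQ\subset\calO$, the algebra $E$ preserves the lattices $L_s$. So it acts $\kappa$-linearly on the non-zero spaces $V_s=L_s/L_{s+1}$, $0\le s\le p$. With $\varepsilon$ ranging over the primitive central idempotents of $E$, we have
\[
n=\sum_{s=0}^p\sum_\varepsilon\dim_\kappa(\varepsilon V_s).
\]
At least $p+1$ terms of this sum are non-zero. Moreover, for every $\varepsilon$ some $\varepsilon V_s$ is non-zero. Otherwise $\varepsilon L_0=\varepsilon^{p+1}L_0\subset\pi L_0$, which is impossible for a non-zero idempotent. If $\varepsilon V_s\ne0$, then the simple algebra $\varepsilon E$ embeds in $\operatorname{End}_\kappa(\varepsilon V_s)$. When $\varepsilon E$ is noncommutative, this forces $\dim_\kappa(\varepsilon V_s)\ge2$. So at least $q$ terms of the sum are $\ge2$. Hence $n\ge p+1+q$, which is~\eqref{eq:pq}.
\end{proof}

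\subsection{The contribution of the constant matrices}\label{subsec:constants}

\begin{proof}[Proof of Theorem~\ref{thm:constants}]
Let $\Gamma=G(\bbZ[x_1,\dots,x_d])$ and $\Gamma'=G(\bbQ[x_1,\dots,x_d])$. We equip $\bbQ[x_1,\dots,x_d]$ with the total degree. Then $\kappa=\bbQ(y_2,\dots,y_d)$, where $y_j$ is the residue of $x_j/x_1$. Compose $\rho\colon\St(K)\to\St(\kappa)$ with the reduction maps at $y_d=0,\dots,y_2=0$ in turn. The result is a $G(\bbQ)$-equivariant map $\rho'\colon\St(K)\to\St(\bbQ)$. It sends $\ap_K$ to $\ap_\bbQ$, so it is the identity on the subspace $\St(\bbQ)\subset\St(K)$. By Lemma~\ref{lem:finite} the formula
\[
\Phi(z)=\sum_{\gamma\in\Gamma'/G(\bbQ)}\gamma\otimes\rho'(\gamma^{-1}z)
\]
defines a homomorphism of $\bbC\Gamma'$-modules from $\St(K)$ to $I=\bbC\Gamma'\otimes_{\bbC G(\bbQ)}\St(\bbQ)$. If $z=g\ap_K$ with $g\in G(\bbQ)$, then the same lemma with $f=1$ shows that only the trivial coset contributes, so $\Phi(z)=1\otimes z$. Hence $\Phi$ is a left inverse of the map $\gamma\otimes z\mapsto\gamma z$, and $I$ is a direct summand of $\St(K)$.

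Fix a root $\alpha$. For a prime $p$ let $g_p=x_\alpha(x_1/p)\in\Gamma'$ and
\[
\Lambda_p=\{h\in G(\bbQ)\mid g_phg_p^{-1}\in\Gamma\}.
\]
Evaluation at the origin shows that $\Lambda_p\le G(\bbZ)$. Clearing the denominators of $g_p^{\pm1}$ shows that $\Lambda_p$ contains a principal congruence subgroup, so it has finite index. As a $\bbC\Gamma$-module, $I$ has a direct summand belonging to the double coset $\Gamma g_pG(\bbQ)$. This summand is induced from the $g_p\Lambda_pg_p^{-1}$-module $g_p\otimes\St(\bbQ)$. By~\eqref{eq:induction} and Proposition~\ref{prop:shift}, applied to both $\Gamma$ and $\Lambda_p$,
\[
\betti_i(\Gamma)=\betti_{i-r}(\Gamma;\St(K))\ge\betti_{i-r}(\Lambda_p;\St(\bbQ))=[G(\bbZ):\Lambda_p]\,\betti_i(G(\bbZ)).
\]

It remains to see that these indices are unbounded. For an integer $s\ne0$, the matrix $x_\alpha(y)x_{-\alpha}(s)x_\alpha(-y)$ over $\bbZ[y]$ is not constant in~$y$. Substituting $y=x_1/p$ shows that $x_{-\alpha}(s)\notin\Lambda_p$ for all large~$p$. Thus, for any given $N$, the cosets $x_{-\alpha}(s)\Lambda_p$ with $0\le s\le N$ are distinct once $p$ is large.
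\end{proof}

\subsection{The universal lattices}\label{subsec:universal}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
The total degree on $\bbZ[x_1,\dots,x_d]$ is of finite type, and $R_0=\bbZ$. Proposition~\ref{prop:shift} and Theorem~\ref{thm:above} give the vanishing for $i\ne n-1$. Let $i=n-1$. If $d\ge2$, apply Theorem~\ref{thm:main} and Example~\ref{ex:graded}. If $d=1$ and $n=2$, apply Theorem~\ref{thm:constants} and $\betti_1(\SL_2(\bbZ))\ne0$. If $d=1$ and $n\ge3$, apply Theorem~\ref{thm:free} to $\bbZ[x]=\bbZ\langle x\rangle$; its proof below is independent of this section.
\end{proof}

\section{Proof of Theorem~\ref{thm:free}}\label{sec:free}

Let $R=\bbZ\langle x_1,\dots,x_d\rangle$ and $F=\bbQ\langle x_1,\dots,x_d\rangle$. We grade $F$ by word length and write $F_+$ for the ideal of elements without constant term. In this section $F$-modules are right modules, and $\GL_n(F)$ acts on the module of columns $F^n$ from the left.

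\subsection{A complex of norms}

A \emph{norm} on $F^n$ is a function $\nu\colon F^n\to\bbR\cup\{-\infty\}$ for which there are a basis $b_1,\dots,b_n$ and real numbers $a_1,\dots,a_n$ with
\[
\nu\Bigl(\sum_jb_jf_j\Bigr)=\max_j\,(a_j+\deg f_j)\qquad(f_j\in F).
\]
We call such a basis \emph{adapted} to~$\nu$. If $\nu'$ is another norm, then $\nu'\le\nu+\max_j(\nu'(b_j)-a_j)$. So the difference of two norms is bounded on $F^n\setminus\{0\}$. The next lemma is a form of Cohn's weak algorithm. We include the proof.

\begin{lemma}\label{lem:max}
The maximum of two norms is a norm.
\end{lemma}

\begin{proof}
Given norms $\nu,\nu'$, filter $V=F^n\oplus F^n$ by $\mu(v,v')=\max(\nu(v),\nu'(v'))$. The finite values of $\mu$ lie in finitely many translates of the non-negative integers, so they form a well-ordered set. The associated graded module $\gr V=\bigoplus_{s\in\bbR}V_{\le s}/V_{<s}$ is a free $F$-module with a homogeneous basis. Let $D\cong F^n$ be the diagonal in $V$, and let $N=\gr D\subset\gr V$.

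Choose homogeneous elements $v_j\in N$ whose images form a $\bbQ$-basis of $N/NF_+$. By induction on the degree they generate~$N$. We claim that they form a basis. If not, take a non-trivial homogeneous relation $\sum_jv_jf_j=0$ of least degree. Reduction modulo $NF_+$ shows that all $f_j$ lie in $F_+$, say $f_j=\sum_if_{ji}x_i$. In a free $F$-module an equation $\sum_iw_ix_i=0$ forces all $w_i$ to vanish. Hence $\sum_jv_jf_{ji}=0$ for each~$i$. One of these is a non-trivial relation of smaller degree, a contradiction.

Choose $b_j\in D$ with leading term~$v_j$. As the $v_j$ are independent, $\mu(\sum_jb_jf_j)=\max_j(\mu(b_j)+\deg f_j)$. By induction on the value of $\mu$, the $b_j$ generate~$D$. So they form a basis of $D$, which has $\dim_\bbQ D/DF_+=n$ elements and is adapted to $\max(\nu,\nu')$.
\end{proof}

Let $Y$ be the simplicial complex whose vertices are the norms with integer values on $F^n\setminus\{0\}$, and whose simplices are the chains
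\begin{equation}\label{eq:simplex}
\nu_0<\nu_1<\dots<\nu_p\quad\text{with}\quad\nu_p\le\nu_0+1
\end{equation}
in the pointwise partial order. The group $\GL_n(F)$ acts on~$Y$. Since it preserves the order, the stabilizer of a simplex fixes that simplex pointwise.

\begin{prop}\label{prop:Y}
The complex $Y$ is contractible. The stabilizer in $\GL_n(F)$ of any simplex of $Y$ is the stabilizer of a norm.
\end{prop}

\begin{proof}
Fix a vertex~$\omega$. For $s\in\bbZ$ put $\theta_s(\nu)=\max(\nu,\omega+s)$, which is a vertex by Lemma~\ref{lem:max}. For a simplex~\eqref{eq:simplex} and $0\le j\le p$ we have
\[
\theta_s(\nu_0)\le\dots\le\theta_s(\nu_j)\le\theta_{s+1}(\nu_j)\le\dots\le\theta_{s+1}(\nu_p)\le\theta_s(\nu_0)+1.
\]
So each $\theta_s$ is a simplicial self-map of $Y$, and the usual triangulation of $Y\times[0,1]$ gives a homotopy from $\theta_s$ to $\theta_{s+1}$. On a given finite subcomplex, $\theta_s$ is the inclusion for $s\ll0$ and is constant for $s\gg0$. Hence $Y$ is contractible.

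For a simplex~\eqref{eq:simplex}, consider the norm
\[
\mu=\max_{0\le j\le p}\Bigl(\nu_j-\frac{j}{p+1}\Bigr).
\]
Let $v\ne0$. Let $j_0$ be the least $j$ with $\nu_j(v)=\nu_0(v)+1$, or $j_0=p+1$ if there is none. Then $\mu(v)=\nu_0(v)+1-j_0/(p+1)$, and it follows that $\nu_j(v)=\lfloor\mu(v)+j/(p+1)\rfloor$ for $0\le j\le p$. Thus an element of $\GL_n(F)$ fixes $\mu$ if and only if it fixes every~$\nu_j$.
\end{proof}

\subsection{Conclusion of proof of Theorem~\ref{thm:free}}

For an integer $N\ge1$ let $E(N)\le\EL_n(R)$ be the subgroup generated by all $e_{ij}(b)$ with $b\in NR$. The following way of clearing denominators is standard in the theory of elementary groups.

\begin{lemma}\label{lem:denominators}
Let $n\ge3$ and $g\in\GL_n(F)$. For every $N$ there is $N'$ with $gE(N')g^{-1}\subset E(N)$.
\end{lemma}

\begin{proof}
The set of all $g$ with this property is closed under products, and it contains the invertible diagonal matrices over~$\bbQ$. By Cohn's theorem~\cite[Section~3]{Cohn}, these matrices and the elementary matrices generate $\GL_n(F)$. So we may assume that $g=e_{kl}(a)$. Choose an integer $q\ge1$ with $qa\in R$.

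If $(i,j)\ne(l,k)$, then $ge_{ij}(b)g^{-1}$ is the product of $e_{ij}(b)$ and an elementary matrix with entry $0$, $ab$ or $-ba$. It therefore lies in $E(N)$ for $b\in qNR$. For the remaining pair choose $s\notin\{k,l\}$ and write
\[
e_{lk}(q^2N^2b)=[e_{ls}(qNb),e_{sk}(qN)]\qquad(b\in R).
\]
The previous case applies to both entries of the commutator, so $N'=q^2N^2$ works.
\end{proof}

Now let $n\ge3$ and $\EL_n(R)\le\Gamma\le\GL_n(R)$. By Proposition~\ref{prop:Y} and Lemma~\ref{lem:upper} it is enough to show that the stabilizer $\Gamma_\mu$ of every norm $\mu$ is $L^2$-acyclic.

Let $g\in\GL_n(F)$ be a matrix whose columns form a basis adapted to $\mu$, with values $a_1\le\dots\le a_n$. Write the stabilizer of $\mu$ in $\GL_n(F)$ as $gPg^{-1}$. Then $\Gamma_\mu$ is isomorphic to $\Lambda=P\cap g^{-1}\Gamma g$. Every $h\in P$ satisfies $\deg h_{ij}\le a_j-a_i$. So $h$ is block upper triangular, with one diagonal block for each distinct value of the $a_i$, and its diagonal blocks have entries in~$\bbQ$. Moreover, $P$ contains $e_{ij}(\bbQ)$ whenever $a_i\le a_j$. By Lemma~\ref{lem:denominators} there is $N\ge1$ such that
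\begin{equation}\label{eq:elementary}
e_{ij}(N)\in\Lambda\quad\text{whenever $i\ne j$ and $a_i\le a_j$.}
\end{equation}

Suppose that $a_1<a_n$. The elements of $\Lambda$ whose diagonal blocks are identity matrices form a nilpotent normal subgroup. It is infinite, since it contains $e_{1n}(N)$. Hence $\Lambda$ is $L^2$-acyclic.

Suppose that $a_1=a_n$. Then $P=\GL_n(\bbQ)$. Multiplying $g$ on the right by an element of $\GL_n(\bbQ)$ gives another adapted basis, so we may assume from the outset that the constant term of $g$ is the identity matrix. For $h\in\Lambda$ the constant term of $ghg^{-1}\in\GL_n(R)$ is then $h$. Thus $\Lambda\le\GL_n(\bbZ)$. By~\eqref{eq:elementary}, $\Lambda$ contains all $e_{ij}(N)$. For $n\ge3$ these matrices generate a subgroup of finite index in $\SL_n(\bbZ)$~\cite{Tits}. So $\Lambda$ is commensurable with $\SL_n(\bbZ)$, and it is $L^2$-acyclic by Borel's theorem.\qed

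\end{document}
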